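\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Rh}{\widehat{\mathbb{R}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Absolutely Continuous Spectra of Quantum Tree Graphs\\
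at Arbitrary Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Kirchhoff Laplacian on a tree of branching number $K\ge2$ whose
edge lengths are independent, with an arbitrary common law of compact support in
$(0,\infty)$. We determine the absolutely continuous spectrum explicitly and show
that it is the whole spectrum, up to a discrete set. The disorder need be neither
weak nor regular. If the atoms of the law have total mass at most $1/K$, the
spectrum is purely absolutely continuous, apart from isolated eigenvalues which
the boundary condition at the root may create. The constant $1/K$ is optimal. The
proof shows that real solutions of the distributional recursion for the
Weyl--Titchmarsh function have a bounded density, and that the Kirchhoff
conditions then make them unstable.
\end{abstract}

\tableofcontents

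\section{Introduction}

The Laplacian of a metric graph describes waves in a network of thin wires, and
random edge lengths are a natural way to introduce disorder into such a network.
On a tree, Aizenman, Sims and Warzel \cite{ASW} proved that the Lebesgue measure
of the absolutely continuous (AC) spectrum in an interval tends to its unperturbed
value as the disorder tends to zero. Anantharaman, Ingremeau, Sabri and Winn
\cite{AISW} later showed that on a compact subset of the interior of the
unperturbed bands the spectrum is purely AC, once the disorder is small enough.
By analogy with the Anderson model, which is localized at strong disorder also on
trees \cite{AM}, one might expect a transition outside this regime. Our purpose is
to show that the AC spectrum never recedes: it fills the spectrum at every
strength of the disorder, and for every distribution of the lengths.

\subsection{The random tree and its Laplacian}

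Let $\T$ be the rooted tree in which the root lies on a single edge, labeled $0$,
while all other vertices, called \emph{inner}, have degree $K+1\ge3$. The $K$
edges which follow an edge $e$, as one moves away from the root, form the set
$\mathcal N_e^+$. Each edge is identified with an interval $[0,L_e]$, oriented
away from the root. Throughout, the $L_e$ are independent and identically
distributed (iid) copies of a variable $L$, whose law $\rho$ has compact support
\[
 \Lambda:=\supp\rho\subset(0,\infty).
\]
We write $p_{\rm at}$ for the total mass of the atoms of $\rho$.

The operator $H$ acts in $\bigoplus_e{\rm L}^2[0,L_e]$ as $\psi\mapsto-\psi''$.
Its domain consists of the continuous functions in $\bigoplus_e{\rm H}^2[0,L_e]$
which satisfy
\begin{equation}\label{eq:bc}
 \psi_e'(L_e)=\sum_{f\in\mathcal N_e^+}\psi_f'(0)\quad\text{for all }e,
 \qquad \cos(\alpha)\,\psi_0(0)=\sin(\alpha)\,\psi_0'(0),
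\end{equation}
with a fixed $\alpha\in[0,\pi)$. If all lengths equal $\ell$, the AC spectrum
consists of the energies $k^2$ with $\dist(k\ell,\pi\Z)\ge\theta$, where
\[
 \theta:=\arctan K^{1/2}-\arctan K^{-1/2},\qquad
 \cos\theta=\frac{2\sqrt K}{K+1}.
\]
Between these bands lie the infinitely degenerate eigenvalues $(\pi n/\ell)^2$,
$n\ge1$ \cite{Sol}.

\subsection{The main result}

\begin{definition}
Let $\Omega$ be the open set of all $k>0$ for which $k\Lambda$ is contained
neither in $[0,\theta]+\pi\Z$ nor in $[-\theta,0]+\pi\Z$. We set
\[
 \Sigma:=\overline{\{k^2:k\in\Omega\}},\qquad
 \Sigma_0:=\{k^2:k>0,\ k\Lambda\subset\pi\Z\}.
\]
\end{definition}

The set $\Sigma_0$ is discrete, and it is empty unless $\Lambda$ consists of
finitely many commensurable lengths.

\begin{theorem}\label{thm:main}
For every $K\ge2$, $\rho$ and $\alpha$ there is a non-random Lebesgue null set
$\mathcal Z\subset\Sigma$ such that the following holds almost surely.
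\begin{enumerate}
\item $\sigma_{\rm ac}(H)=\Sigma$. In each component of
$\R\setminus(\Sigma\cup\Sigma_0)$ the spectrum consists of at most one simple
eigenvalue, and there is none if $\alpha=0$.
\item The spectral measures of $H$ are purely AC on $\Sigma\setminus\mathcal Z$.
\item If $p_{\rm at}\le1/K$, they are purely AC on all of $\Sigma$. In particular,
for $\alpha=0$ the operator then has no singular spectrum, and $\sigma(H)=\Sigma$.
\end{enumerate}
\end{theorem}

The main theorem of \cite{ASW} is the continuity at $\lambda=0$ in the following
consequence. Here $\mathcal L$ denotes the Lebesgue measure.

\begin{corollary}\label{cor:main}
Let $H_\lambda$ correspond to the lengths $L_e=\ell\exp(\lambda\omega_e)$, with
bounded iid variables $\omega_e$. For every $\lambda\ge0$ and every interval $I$,
almost surely
\[
 \mathcal L\big(I\cap\sigma_{\rm ac}(H_\lambda)\big)
 =\mathcal L\big(I\cap\sigma(H_\lambda)\big).
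\]
This quantity is non-random, and it is a continuous function of
$\lambda\in[0,\infty)$.
\end{corollary}

\begin{remarks}\leavevmode
\begin{enumerate}
\item If $\Lambda=[\ell_-,\ell_+]$ with $\ell_-<\ell_+$, then $\Sigma$ is the union
over $\ell\in\Lambda$ of the bands and of the degenerate eigenvalues described
above. It contains all $k^2$ with $k\ge\theta/(\ell_+-\ell_-)$. The theorem thus
gives new information even at weak disorder: the AC spectrum reaches the spectral
edges, it contains a half-line, and the degenerate eigenvalues broaden into AC
bands.
\item For $p_{\rm at}>1/K$, as for a Bernoulli law, eigenvalues may occur in
$\mathcal Z$ (Section~\ref{sec:ext}). We do not decide whether $\mathcal Z$ can
then carry singular continuous spectrum. In the perturbative regime this is
excluded by \cite[Thm.~1.7]{AISW}, which also covers trees of finite cone type and
$\delta$-couplings, neither of which is treated here.
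\item For the Anderson model on a tree, AC spectrum at weak disorder was first
established by Klein \cite{Kl}. Aizenman and Warzel \cite{AW} discovered that
resonances produce AC spectrum when the Green function fails, at an exponential
rate, to be summable. Using their criterion, Drogin and Smart \cite{DS} proved
that the whole spectrum is AC for small bounded potentials. The last two works
assume a regular density. The resonance principle of \cite{AW} guides our proof,
although we do not use the theorems of that paper.
\item Independence between the branches is essential. Radially symmetric random
lengths lead to localization \cite{HP,DFS}.
\end{enumerate}
\end{remarks}

\section{An outline of the proof}

\subsection{The Weyl--Titchmarsh function and its recursion}

Let $z=E+i\eta$ lie in the open upper half-plane $\C^+$, and let $\kappa=\sqrt z$
be the root in the first quadrant. We use the following facts from
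\cite[Sect.~2 and App.~A]{ASW}.

On the subtree formed by an edge $e$ and its descendants, the equation
$-\psi''=z\psi$ with Kirchhoff conditions has exactly one square-integrable
solution with $\psi_e(0)=1$. The Weyl--Titchmarsh (WT) function
$R_e(z):=\psi_e'(0)$ is a Herglotz function, that is, an analytic map
$\C^+\to\C^+$. The ratios $\zeta_e:=R_e/\kappa$ obey
\begin{equation}\label{eq:rec}
 \zeta_e=T_{\kappa L_e}(S_e),\qquad S_e:=\sum_{f\in\mathcal N_e^+}\zeta_f,\qquad
 T_\varphi(x):=\frac{x\cos\varphi+\sin\varphi}{\cos\varphi-x\sin\varphi}.
\end{equation}
In the coordinate $m(\zeta):=(\zeta-i)/(\zeta+i)$ the map $T_\varphi$ is
multiplication by $e^{2i\varphi}$. At the end vertex $v$ of $e$ the Green function
of $H$ is
\begin{equation}\label{eq:green}
 G(v,v;z)=-\Big(R_v^-(z)+\sum_{f\in\mathcal N_e^+}R_f(z)\Big)^{-1},
\end{equation}
where the Herglotz function $R_v^-$ does not involve the edges beyond $v$.

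Integration by parts gives $R_e=z\|\psi\|^2-\|\psi'\|^2$, and hence
\begin{equation}\label{eq:im}
 \Im R_e=\eta\|\psi\|^2,\qquad
 \Im\zeta_e=\Im\kappa\,\big(\|\psi\|^2+|\kappa|^{-2}\|\psi'\|^2\big)>0 .
\end{equation}
The $\zeta_e(z)$ thus have a common law $\nu_z$ on $\C^+$. Those belonging to
disjoint subtrees are independent.

We view $\Rh:=\R\cup\{\infty\}$ as a circle of length $\pi$, with the coordinate
$u=\arctan x$. The length measure is $du=dx/(1+x^2)$, and $|B|$ is the length of
$B\subset\Rh$. For real $\varphi$, the map $T_\varphi$ rotates this circle by
$\varphi$. The M\"obius map
\[
 F_\varphi(x):=T_\varphi(Kx)
\]
has normalized trace $2\cos\varphi/\cos\theta$. It is therefore elliptic if
$\dist(\varphi,\pi\Z)>\theta$, and it has a fixed point in $\Rh$ otherwise.

\subsection{Limit laws}

\begin{definition}
A \emph{limit law} at $E>0$ is a weak limit of $\nu_{E+i\eta}$ along a sequence
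$\eta\downarrow0$, taken on the compact space $\C^+\cup\Rh$. A \emph{real
solution} for a random real angle $\varphi$ is a probability measure $\nu$ on $\R$
such that
\begin{equation}\label{eq:rde}
 \zeta_0:=T_\varphi(\zeta_1+\dots+\zeta_K)
\end{equation}
has law $\nu$ whenever $\zeta_1,\dots,\zeta_K$ are iid with law $\nu$ and
independent of $\varphi$.
\end{definition}

Let $\cD:=\{k>0:\P(kL\in\pi\Z)>0\}$, which is a countable set. Most of our work
goes into the following statement.

\begin{theorem}\label{thm:limit}
Let $k\in\Omega\setminus\cD$, and let $\nu$ be a limit law at $E=k^2$ with
$\nu(\{\infty\})=0$. Then $\nu(\C^+)=1$.
\end{theorem}

If $\nu(\{\infty\})=0$, one can pass to the limit in \eqref{eq:rec}, so $\nu$ is
reproduced by \eqref{eq:rde} with $\varphi=kL$. There $\zeta_0\in\Rh$ if and only
if $\zeta_1,\dots,\zeta_K$ are all real. Hence $\nu(\R)=\nu(\R)^K$, as in
\cite[Lemma~4.1]{AW}. To prove Theorem~\ref{thm:limit} we thus have to show that
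a limit law cannot be a real solution.

\subsection{The mechanism}

We measure the distance from $\Rh$ by
\[
 Y(\zeta):=\frac{\Im\zeta}{|\zeta+i|^2}=\frac{1-|m(\zeta)|^2}{4}.
\]
Since $|e^{2i\kappa L_e}|\le1$, the recursion implies
\begin{equation}\label{eq:Y}
 Y(\zeta_e)\ge Y(S_e)=\sum_{f\in\mathcal N_e^+}w_f^2\,Y(\zeta_f),\qquad
 w_f:=\frac{|\zeta_f+i|}{|S_e+i|}.
\end{equation}
What is special about the Kirchhoff conditions is that, whatever the lengths,
\begin{equation}\label{eq:l1}
 \sum_{f\in\mathcal N_e^+}w_f\ \ge\ \frac{|S_e+iK|}{|S_e+i|}\ >\ 1 .
\end{equation}
This is the failure of summability which drives the proof. We exploit it in three
steps.
\begin{enumerate}
\item A real solution has a bounded density, however singular $\rho$ is
(Section~\ref{sec:reg}). The side branches of a path therefore act on it as a
random potential with a density.
\item This regularity and \eqref{eq:l1} imply that, for some $N$, the product of
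the $w_f$ along a path of length $N$ exceeds $1$ with probability at least
$2K^{-N}$ (Section~\ref{sec:prod}).
\item Since there are $K^N$ such paths, \eqref{eq:Y} would make large values of
$Y$ more likely at the root than in generation $N$. This contradicts the equality
of their laws (Section~\ref{sec:inst}).
\end{enumerate}
Testing real solutions for stability goes back to Abou-Chacra, Anderson and
Thouless \cite{AAT}, and the amplification of the upper quantiles of the imaginary
part is central to \cite{AW}. At weak disorder, limit laws on the boundary are
also excluded, by other means, in \cite{JLW}.

Below, $c$ and $C$ are positive constants which may change from line to line.

\section{Regularity of real solutions}\label{sec:reg}

\begin{theorem}\label{thm:reg}
If $k\in\Omega$, every real solution $\nu$ for $\varphi=kL$ is absolutely
continuous. If moreover $k\notin\cD$, then $\nu\le C\,du$.
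\end{theorem}

We prove the two assertions in turn. We write $\sigma:=\nu^{*K}$ and
$\beta:=\nu^{*(K-1)}$, and note that $\nu$ is an average of rotations of $\sigma$.
For the support $A$ of $\nu$ in $\Rh$, \eqref{eq:rde} gives
\begin{equation}\label{eq:supp}
 T_\varphi(x_1+\dots+x_K)\in A\qquad
 \text{for all }\varphi\in k\Lambda\text{ and }x_1,\dots,x_K\in A\cap\R.
\end{equation}

\subsection{Absolute continuity}

The first lemma is in the spirit of the Mackey--Weil theorem on groups with a
quasi-invariant measure \cite{Mac}.

\begin{lemma}\label{lem:transl}
Let $\nu$ be a probability measure and $\tau$ a finite measure on $\R$. If
$\nu*\delta_y\ll\tau$ for $\nu$-almost all $y$, then $\nu$ is either purely atomic
or absolutely continuous.
\end{lemma}

\begin{proof}
Let $D(y):=\|\nu*\delta_y-\nu\|$, in the total variation norm. This function is
even, subadditive and lower semicontinuous. It vanishes only at $0$ and tends to
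$2$ at infinity. Thus $d(y,y'):=D(y-y')$ is a metric whose closed balls are closed
in the usual topology.

Suppose that $\nu$ is not purely atomic. Since ${\rm L}^1(\tau)$ is separable, for
each $n$ countably many closed $d$-balls of radius $1/n$ cover a set of full
$\nu$-measure. Keeping a sufficiently large finite number of them and intersecting
over $n$, we obtain a $d$-totally bounded Borel set $B$ whose measure exceeds both
$3/4$ and the total mass of the atoms. In particular $B$ is infinite, so there are
$y_n>0$ with $D(y_n)\to0$. By the properties of $D$, also $y_n\to0$. Furthermore,
if $D(y)\le1/2$ then $\nu(B-y)>1/4$, so that $y\in B-B$. Hence $\{D\le1/2\}$ is
$d$-totally bounded.

Fix $0<\varepsilon<1/4$, and let $t_n$ be the first positive multiple of $y_n$
with $D(t_n)>\varepsilon$. For large $n$ we have $D(t_n)\le1/2$. Along a
subsequence, $(t_n)$ is therefore $d$-Cauchy and converges in the usual sense to
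some $t$. By semicontinuity, $D(t_n-t)\le\liminf_jD(t_n-t_j)$, which tends to zero.
Thus $D(t)\ge\varepsilon$, and so $t>0$. Each $s\in[0,t)$ is a limit of multiples
of $y_n$ lying in $[0,t_n)$, whence $D(s)\le\varepsilon$.

We have shown that $D(s)\to0$ as $s\to0$. Consequently $\nu$ is the norm limit of
its convolutions with the uniform distributions on $[0,s]$, and it is absolutely
continuous.
\end{proof}

For $1\le j\le K$, write \eqref{eq:rde} as $\zeta_0=g_j\zeta_j$, where the random
M\"obius map $g_j(x):=T_\varphi(x+\sum_{1\le l\le K,\,l\ne j}\zeta_l)$ is
independent of $\zeta_j$. Under a logarithmic moment condition the next lemma
would follow from the finiteness of the Furstenberg entropy \cite{Le}. We have no
such moment at our disposal, and use instead a tightness argument of the kind
introduced by Dekking and Host \cite{DH}.

\begin{lemma}\label{lem:qi}
For any real solution $\nu$, the image measure $g_1\nu$ is almost surely
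absolutely continuous with respect to $\nu$.
\end{lemma}

\begin{proof}
Let $B(x,\delta)$ be the closed ball in $\Rh$, and put
$f_\delta(x):=\nu(B(x,\delta))$ for $0<\delta\le1$. For any probability measure
$\nu'$ on $\Rh$ and any $a\ge1$,
\begin{equation}\label{eq:cover}
 \int\frac{\nu'(B(x,a\delta))}{f_\delta(x)}\,\nu(dx)\le4a+3 .
\end{equation}
Indeed, divide the circle into equal arcs $I$ of length between $\delta/2$ and
$\delta$. Then $f_\delta\ge\nu(I)$ on $I$, and no point lies within distance
$a\delta$ of more than $4a+3$ of the arcs.

For non-negative random variables, write $X_\delta\preceq X'_\delta$ if
$\sup_\delta\P(X_\delta>tX'_\delta)\to0$ as $t\to\infty$. This relation is
transitive. Let $a_j$ be a Lipschitz constant of both $g_j$ and $g_j^{-1}$ on
$\Rh$. Then
\[
 f_\delta(\zeta_0)\le(g_j^{-1}\nu)\big(B(\zeta_j,a_j\delta)\big),\qquad
 (g_1\nu)\big(B(\zeta_0,\delta)\big)\le\nu\big(B(\zeta_1,a_1\delta)\big).
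\]
Conditioning on $g_j$ and applying \eqref{eq:cover} with Markov's inequality, we
get
\begin{equation}\label{eq:prec}
 f_\delta(\zeta_0)\preceq f_\delta(\zeta_j)\quad(1\le j\le K),\qquad
 (g_1\nu)\big(B(\zeta_0,\delta)\big)\preceq f_\delta(\zeta_1).
\end{equation}

Let $q_\delta>0$ be a median of $f_\delta(\zeta_0)$. Restrict $\delta$ to a
sequence tending to $0$ along which $(f_\delta(\zeta_j)/q_\delta)_{j=0}^K$
converges in law to some $(U_j)_{j=0}^K$ in $[0,\infty]^{K+1}$. The $U_j$ have a
common law with median $1$, and $U_1,\dots,U_K$ are independent. By
\eqref{eq:prec}, almost surely $U_0>0$ implies $U_j>0$ for all $j$, and
$U_0=\infty$ implies $U_j=\infty$ for all $j$. Each of the numbers $\P(U_0>0)$ and
$\P(U_0=\infty)$ is therefore at most its own $K$th power. As the median is $1$,
they equal $1$ and $0$ respectively. Hence
$f_\delta(\zeta_1)\preceq f_\delta(\zeta_0)$ along the sequence, and so
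\begin{equation}\label{eq:prec2}
 (g_1\nu)\big(B(\zeta_0,\delta)\big)\preceq\nu\big(B(\zeta_0,\delta)\big).
\end{equation}

Given $g_1$, the point $\zeta_0$ has law $g_1\nu$. By the differentiation theorem
for measures \cite[Ch.~2]{Mat}, the ratio
$(g_1\nu)(B(x,\delta))/\nu(B(x,\delta))$ tends to infinity almost everywhere with
respect to the $\nu$-singular part of $g_1\nu$. In view of \eqref{eq:prec2}, that
part vanishes almost surely.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm:reg}]
Fix typical values of $\varphi,\zeta_3,\dots,\zeta_K$ in Lemma~\ref{lem:qi} and
let $y=\zeta_2$ vary. This gives the hypothesis of Lemma~\ref{lem:transl}, with
$\tau$ a translate of the restriction of $T_{-\varphi}\nu$ to $\R$. It remains to
exclude that $\nu$ is purely atomic.

Suppose it is, and let $a$ be the mass of its largest atom. Then $\sigma$, and
hence $\nu*\nu$, has an atom of mass at least $a$. But
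$\sum_y\nu(\{y\})\nu(\{x-y\})\ge a$ forces $\nu(\{x-y\})=a$ for every atom $y$.
So the number $n$ of atoms is finite. Since $\sigma$ has at least $2n-1$ atoms,
\eqref{eq:supp} gives $n=1$. The single atom is a fixed point of $F_\varphi$ for
all $\varphi\in k\Lambda$. This determines $\varphi$ modulo $\pi$ and implies
$\dist(\varphi,\pi\Z)\le\theta$, contrary to $k\in\Omega$.
\end{proof}

\subsection{A bound on the density}

The second assertion of Theorem~\ref{thm:reg} follows from the first and the next
lemma, upon truncating the density of $\nu$. We allow general angles because the
lemma will be used again in Section~\ref{sec:spec}. Set
$\varepsilon_0:=1/(24K^3)$.

\begin{lemma}\label{lem:dens}
For each $r\in(0,1)$ there are $\varepsilon,C>0$, depending only on $r$ and $K$,
with the following property. Let $\nu$ be a real solution for an angle $\varphi$
with $\P(\dist(\varphi,\pi\Z)<r)\le\varepsilon_0$. If $\nu=\nu_1+\nu_2$ with
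positive measures satisfying $\nu_1\le B\,dx$ and $\nu_2(\R)\le\varepsilon$, then
$\nu\le CB\,du$.
\end{lemma}

\begin{proof}
Let $V_h:=\Rh\setminus[-h,h]$, and fix $h$ so large that $|V_h|<r$. Put
$C_1:=1+K^2h^2$ and $\varepsilon:=\varepsilon_0/C_1$. Given $\delta>0$, write
$|I|_\delta:=\max(|I|,\delta)$, and let $Q\le1/\delta$ be the least constant such
that $\sigma(I)\le Q|I|_\delta$ for all arcs $I$. Then $\nu(I)\le Q|I|_\delta$ as
well.

An arc $I\subset[-Kh,Kh]$ has Euclidean length at most $C_1|I|$. From
$\sigma=\nu_1*\beta+\nu_2*\beta$ we thus obtain
\begin{equation}\label{eq:d1}
 \sigma(I)\le C_1B|I|+\varepsilon\sup_y\nu(I-y)\le Q'|I|_\delta,\qquad
 Q':=C_1B+\varepsilon_0Q .
\end{equation}
If $I\subset V_h$ and $\dist(\varphi,\pi\Z)\ge r$, then
$T_{-\varphi}I\subset[-h,h]$. Therefore
\begin{equation}\label{eq:d2}
 \nu(I)=\E\,\sigma(T_{-\varphi}I)\le(Q'+\varepsilon_0Q)|I|_\delta
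 \qquad\text{for arcs }I\subset V_h .
\end{equation}

Now let $I\subset V_{Kh}$, and suppose that $\zeta_1+\dots+\zeta_K\in I$. Let
$\zeta_j$ be a term of largest modulus and $b$ the sum of the others. Then
$\zeta_j$ belongs to
\[
 (I-b)\cap\{x\in V_h:(K-1)|x|\ge|b|\},
\]
which consists of at most two arcs. On them the derivative of $x\mapsto x+b$ with
respect to arc length is $(1+x^2)/(1+(x+b)^2)\ge K^{-2}$, so each has length at
most $K^2|I|$. Summing over $j$, conditioning on the other terms and using
\eqref{eq:d2}, we find
\begin{equation}\label{eq:d3}
 \sigma(I)\le2K^3(Q'+\varepsilon_0Q)|I|_\delta .
\end{equation}

Any arc splits into at most three arcs to which \eqref{eq:d1} or \eqref{eq:d3}
applies. Hence $Q\le6K^3(C_1B+2\varepsilon_0Q)=6K^3C_1B+Q/2$. The resulting bound
$Q\le12K^3C_1B$ does not depend on $\delta$.
\end{proof}

\section{Products of transfer matrices}\label{sec:prod}

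In this section $k\in\Omega\setminus\cD$, and $\nu$ is a real solution for $kL$.
The map $x\mapsto T_\varphi(x+b)$ is represented by
\[
 M(\varphi,b):=
 \begin{pmatrix}\cos\varphi&\sin\varphi\\-\sin\varphi&\cos\varphi\end{pmatrix}
 \begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad
 \tr M(\varphi,b)=2\cos\varphi-b\sin\varphi .
\]
Let $\Phi_n$ be a product of $n$ independent copies of $M(kL,b)$, where $b$ has
law $\beta$ and is independent of $L$.

For $g\in{\rm SL}_2(\R)$ and $x=\tan u$, set
$w(g,x):=\|g\,(\sin u,\cos u)^{\rm t}\|^{-1}$. Then $w(g,x)^2$ is the derivative
of $g$ at $x$ with respect to arc length, and
\begin{equation}\label{eq:cocycle}
 w(g'g,x)=w(g',gx)\,w(g,x),\qquad w(M(\varphi,b),x)=\frac{|x+i|}{|x+b+i|}.
\end{equation}
The last expression is the weight in \eqref{eq:Y}. If $\vartheta$ is the distance
from $x$ to a most contracted direction of $g$, then
\begin{equation}\label{eq:svd}
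 w(g,x)^{-2}=\|g\|^2\sin^2\vartheta+\|g\|^{-2}\cos^2\vartheta .
\end{equation}
In particular $\|g\|^{-1}\le w(g,x)\le\|g\|$. Our aim is the following estimate.

\begin{theorem}\label{thm:return}
There is an $N\ge1$ such that $\P\big(w(\Phi_N,x)>1\big)\ge2K^{-N}$ for all
$x\in\Rh$.
\end{theorem}

\subsection{Spreading over the circle}

The next lemma accounts for the form of the set $\Omega$.

\begin{lemma}\label{lem:ell}
There are $\varphi\in k\Lambda$ and $b\in\supp\beta$ with $|\tr M(\varphi,b)|<2$.
\end{lemma}

\begin{proof}
Since $A\cap\R$ is dense in $A=\supp\nu$, \eqref{eq:supp} gives
$F_\varphi(A)\subset A$ for all $\varphi\in k\Lambda$.

Suppose first that $\dist(\varphi,\pi\Z)>\theta$ for some $\varphi\in k\Lambda$.
Then $F_\varphi$ is conjugate to a rotation, so $F_\varphi(A)=A$. By
\eqref{eq:supp}, the closed subset $A\cap\R$ of $\R$ then contains the mean of any
$K$ of its points, and is therefore an interval. Thus $A$ is connected. Since
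$F_\varphi$ has no fixed point in $\Rh$, $A$ is neither a point nor a proper arc.
Hence $A=\Rh$, and we can take $b=0$.

Otherwise, as $k\in\Omega$, the set $k\Lambda$ contains modulo $\pi$ two angles
$\varphi_+$ and $-\varphi_-$ with $\varphi_\pm\in(0,\theta]$. For either of them
every forward orbit of $F_\varphi$ converges to a fixed point, that is, to a root
of
\[
 Kx^2\sin\varphi+(K-1)x\cos\varphi+\sin\varphi=0 .
\]
The roots have product $1/K$ and sum $-(1-1/K)\cot\varphi$. Hence $A$ contains
points $x_+\in(-\cot\varphi_+,0)$ and $x_-\in(0,\cot\varphi_-)$. The numbers
$jx_-+(K-1-j)x_+$, $0\le j\le K-1$, lie in $\supp\beta$. They pass from a negative
to a positive value in steps shorter than $\cot\varphi_++\cot\varphi_-$, so one of
them, $b$, lies in $(-\cot\varphi_-,\cot\varphi_+)$. If $b\ge0$ then
$\tr M(\varphi_+,b)\in(0,2)$, and if $b\le0$ then $\tr M(-\varphi_-,b)\in(0,2)$.
\end{proof}

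\begin{lemma}\label{lem:doeblin}
There are $n_0\ge1$, $c_0>0$ and $C_0\ge1$ such that
\begin{equation}\label{eq:doeblin}
 \P\big(\Phi_{n_0}x\in B,\ \|\Phi_{n_0}\|\le C_0\big)\ge c_0|B|
\end{equation}
for all $x\in\Rh$ and all Borel sets $B\subset\Rh$. Moreover, for every $t$ there
is an $n$ with $\P(\|\Phi_n\|>t)>0$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:reg}, $\sigma$ has a continuous density on $\R$. By Fatou's
lemma, $\nu$ and then $\beta$ have lower semicontinuous densities. The set where
the density of $\beta$ is positive is open and dense in $\supp\beta$.
Lemma~\ref{lem:ell} therefore provides $\varphi\in k\Lambda$ and a compact interval
$J$ of positive length such that $\beta\ge c\,dx$ on $J$, and $M_b:=M(\varphi,b)$
is elliptic for all $b\in J$.

The matrix $M_b$ is conjugate to a rotation by an angle $\tau(b)$, where the angle
and the conjugating matrix are continuous in $b$. Ellipticity requires
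$\sin\varphi\ne0$, so the trace, and with it $\tau$, takes different values at the
endpoints $b_0,b_1$ of $J$. As $b$ traverses $J$, the point $M_b^nx$ winds through
the angle $n(\tau(b_1)-\tau(b_0))+O(1)$, uniformly in $x$. For a sufficiently
large $n_1$ we thus have
\begin{equation}\label{eq:onto}
 \{M_b^{n_1}x:b\in J\}=\Rh\qquad\text{for all }x\in\Rh .
\end{equation}

Restricting to $b\in J$ and to $kL$ close to $\varphi$, we find non-empty open
arcs $U\ni0$ and $V$ such that
\[
 \P(\Phi_1x\in B,\ \|\Phi_1\|\le C)\ge c\,|B\cap V|\qquad\text{for }x\in U .
\]
The matrices $M_b^{n_1}$ lie in the support of $\Phi_{n_1}$. If $C$ exceeds their
norms, then by \eqref{eq:onto} the functions
\[
 x\mapsto\P(\Phi_{n_1}x\in U,\ \|\Phi_{n_1}\|<C),\qquad
 y\mapsto\P(y\in\Phi_{n_1}V,\ \|\Phi_{n_1}\|<C)
\]
are positive on $\Rh$. Being lower semicontinuous, they are bounded away from
zero. Finally, a matrix $g$ with $\|g\|<C$ maps $1_V\,du$ to a measure which is at
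least $C^{-2}1_{gV}\,du$. Composing three independent blocks of lengths $n_1$, $1$
and $n_1$ yields \eqref{eq:doeblin}.

The closed semigroup generated by the $M_b$, $b\in J$, contains $M_{b_0}^{-1}$,
because $M_{b_0}$ is elliptic. It therefore contains all powers of the non-trivial
shear $M_{b_0}^{-1}M_{b_1}$, and is unbounded. This proves the last assertion.
\end{proof}

\subsection{Growth and return}

We now bring in the inequality \eqref{eq:l1}.

\begin{lemma}\label{lem:growth}
$K^n\,\E\|\Phi_n\|^{-1}\to\infty$ as $n\to\infty$.
\end{lemma}

\begin{proof}
For a positive measure $\mu$ on $\Rh$ define
\[
 (\mathcal P\mu)(B):=K\int\E\big[w(\Phi_1,x)\,1_B(\Phi_1x)\big]\,\mu(dx).
\]
By \eqref{eq:cocycle}, $\mathcal P^n$ is given by the same formula with $K^n$ and
$\Phi_n$. In the notation of \eqref{eq:rde}, the symmetry among
$\zeta_1,\dots,\zeta_K$ gives
\[
 (\mathcal P\nu)(B)=\E\bigg[1_B(\zeta_0)\,
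 \frac{|\zeta_1+i|+\dots+|\zeta_K+i|}{|\zeta_1+\dots+\zeta_K+i|}\bigg].
\]
By \eqref{eq:l1}, $\mathcal P\nu=\nu+\nu'$ with a positive measure $\nu'\ne0$. By
\eqref{eq:doeblin} and Theorem~\ref{thm:reg},
$\mathcal P^{n_0}\nu'\ge c\,du\ge c'\nu$ for some $c'>0$. Hence
$\mathcal P^{n_0+1}\nu\ge(1+c')\nu$. Since $\mathcal P^n\nu$ increases with $n$,
there is an $a>1$ such that
\[
 K^n\int\E\,w(\Phi_n,x)\,\nu(dx)\ge c\,a^n\qquad\text{for all }n .
\]
For $0<s<1$, \eqref{eq:svd} implies
\[
 w(g,x)\le\min\Big\{\|g\|,\frac1{\|g\|\sin\vartheta}\Big\}
 \le\|g\|^{-s}(\sin\vartheta)^{-(1+s)/2}.
\]
As $\nu\le C\,du$, we get $\int w(g,x)\,\nu(dx)\le C_s\|g\|^{-s}$. Jensen's
inequality now gives
\[
 \E\|\Phi_n\|^{-1}\ge\big(\E\|\Phi_n\|^{-s}\big)^{1/s}\ge c_s\,(a/K)^{n/s}.
\]
It remains to take $s$ so close to $1$ that $K(a/K)^{1/s}>1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:return}]
Let $1\le t\le\|g\|$. By \eqref{eq:svd}, $w(g,y)>t/2$ whenever
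$\sin\vartheta\le1/(t\|g\|)$, which holds on an arc of length at least
$1/(t\|g\|)$. So \eqref{eq:doeblin} implies, for every $x$,
\begin{equation}\label{eq:aim}
 \P\Big(w(g\,\Phi_{n_0},x)>\frac t{2C_0}\Big)\ge\frac{c_0}{t\,\|g\|}.
\end{equation}

Write $\Phi_{2n+n_0}=\Phi''\Phi_{n_0}\Phi'$ with independent factors, where
$\Phi'$ and $\Phi''$ are copies of $\Phi_n$. On the event
$\|\Phi'\|\le\|\Phi''\|$, apply \eqref{eq:aim} at the point $\Phi'x$, with
$g=\Phi''$ and $t=\|\Phi'\|$. Since $w(\Phi',x)\ge1/t$, we obtain
\[
 \P\Big(w(\Phi_{2n+n_0},x)>\frac1{2C_0}\Big)
 \ge c_0\,\E\,\frac{1\{\|\Phi'\|\le\|\Phi''\|\}}{\|\Phi'\|\,\|\Phi''\|}
 \ge\frac{c_0}2\big(\E\|\Phi_n\|^{-1}\big)^2 ,
\]
where the last step uses the symmetry between $\Phi'$ and $\Phi''$.

Next choose $n_2$ with $\P(\|\Phi_{n_2}\|>4C_0^2)>0$. By \eqref{eq:aim} with
$t=4C_0^2$, there is a $c_1>0$ such that
$\P(w(\Phi_{n_2+n_0},y)>2C_0)\ge c_1$ for all $y$. For $N=2n+2n_0+n_2$ the two
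estimates combine to
\[
 K^N\,\P\big(w(\Phi_N,x)>1\big)\ge\frac{c_0c_1}2\big(K^n\,\E\|\Phi_n\|^{-1}\big)^2 .
\]
By Lemma~\ref{lem:growth} the right side exceeds $2$ for large $n$.
\end{proof}

\section{Instability of real solutions}\label{sec:inst}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Suppose that $\nu_{z_j}\to\nu$, where $z_j=E+i\eta_j$, $\eta_j\downarrow0$, and
$\nu$ is a real solution. Take $N$ from Theorem~\ref{thm:return} and put
$q:=K^{-2N}$. Let $\mathcal E_N$ be the set of the $K^N$ edges of generation $N$,
the root edge forming generation $0$. For $e\in\mathcal E_N$ let $W_e$ be the
product of the weights $w_f$ over the edges of generations $1,\dots,N$ on the path
to $e$. Iterating \eqref{eq:Y} gives
\begin{equation}\label{eq:YN}
 Y(\zeta_0)\ge W_e^2\,Y(\zeta_e).
\end{equation}

Since $Y>0$ on $\C^+$, there is a $t_j>0$ with
\[
 \nu_{z_j}(Y>t_j)\le q\le\nu_{z_j}(Y\ge t_j).
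\]
Mark an edge $e\in\mathcal E_N$ if $Y(\zeta_e(z_j))>t_j$. In case of equality,
mark it according to an independent coin, whose bias is chosen so that the total
probability of a mark is $q$. Let $B_e$ be the event that $e$ is marked and
$W_e>1$. By \eqref{eq:YN}, $B_e$ implies $Y(\zeta_0(z_j))>t_j$. As $\zeta_0(z_j)$
also has law $\nu_{z_j}$,
\begin{equation}\label{eq:upper}
 \P\Big(\bigcup_{e\in\mathcal E_N}B_e\Big)\le q\qquad\text{for every }j .
\end{equation}

The pairs consisting of $\zeta_e(z_j)$ and the mark of $e$, $e\in\mathcal E_N$, are
iid and independent of the lengths in generations $0,\dots,N-1$. Pass to a
subsequence along which they converge in law, and denote by $\P_\infty$ the
limiting joint law of the pairs and those lengths. Under $\P_\infty$, define
$\zeta_f$ in the earlier generations by \eqref{eq:rec} with $\kappa=k$. All these
variables have law $\nu$, so they are almost surely finite and real. At such
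configurations the $W_e$ are continuous functions of $\kappa$, the lengths, and
the values in generation $N$. Since the inequalities $W_e>1$ are strict, the
portmanteau theorem shows that \eqref{eq:upper} also holds for $\P_\infty$.

On the other hand, under $\P_\infty$ the side branches of the path to $e$
contribute independent sums of law $\beta$. By \eqref{eq:cocycle},
$W_e=w(\Phi,\zeta_e)$, where $\Phi$ is a copy of $\Phi_N$ which is independent of
$\zeta_e$ and its mark. Theorem~\ref{thm:return} gives
$\P_\infty(B_e)\ge2K^{-N}q$. The marks being independent,
$\P_\infty(B_e\cap B_{e'})\le q^2$ for $e\ne e'$. Hence
\[
 \P_\infty\Big(\bigcup_{e\in\mathcal E_N}B_e\Big)\ge2q-\tfrac12K^{2N}q^2=\tfrac32\,q,
\]
which is a contradiction.
\end{proof}

\section{From the Weyl--Titchmarsh function to the spectrum}\label{sec:spec}

\subsection{Energies of tightness}

Let $\cT$ be the set of all $E=k^2$ with $k\in\Omega\setminus\cD$ for which the
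family $\{\nu_{E+i\eta}:0<\eta\le1\}$ is tight in $\C$. Equivalently, no limit law
at $E$ charges $\infty$. This is a non-random Borel set, and we define
\[
 \mathcal Z:=\Sigma\setminus\cT .
\]
Herglotz functions have finite boundary values almost everywhere. By Fubini's
theorem, for almost every $E>0$ the limit $\zeta_0(E+i0)$ thus exists and is finite
almost surely, which implies tightness. By Lemma~\ref{lem:sets}, only countably
many points of $\Sigma$ are not of the form $k^2$ with $k\in\Omega\setminus\cD$.
Hence $\mathcal Z$ is a null set. If $p_{\rm at}\le1/K$, the next lemma shows that
it is countable.

\begin{lemma}\label{lem:atoms}
If $p_{\rm at}\le1/K$, then no limit law at any $E=k^2>0$ has an atom in $\Rh$.
\end{lemma}

\begin{proof}
Let $\nu$ be a limit law, $\mathcal A$ the set of its atoms in $\Rh$, and
$a:=\nu(\mathcal A)$. Take a joint limit $(\zeta_1,\dots,\zeta_K,S)$ in law of $K$
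independent variables and their sum. Then $S=\sum_j\zeta_j$ whenever all $\zeta_j$
are finite, and $T_{kL}(S)$ has law $\nu$ for an independent $L$.

Consider the event $T_{kL}(S)\in\mathcal A$, on which $S\in\Rh$. Given $S$, it
confines $L$ to a countable set, so almost surely on this event $L$ is an atom of
$\rho$. If no $\zeta_j$ lies in $\mathcal A$, then almost surely all of them are
finite, and hence real on this event. Given $L,\zeta_2,\dots,\zeta_K$, the
variable $\zeta_1$ is then confined to a countable subset of
$\R\setminus\mathcal A$, which has probability zero. Thus almost surely on the
event some $\zeta_j$ lies in $\mathcal A$, and
\[
 a\le p_{\rm at}\big(1-(1-a)^K\big)\le K^{-1}\big(1-(1-a)^K\big).
\]
Since $K\ge2$, this forces $a=0$.
\end{proof}

\subsection{Averaging over a subtree}

To exclude singular spectrum we follow the spectral averaging strategy of Simon
and Wolff \cite{SW}. As $\rho$ need not have a density, we average over an entire
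subtree. The proof uses the projection of a law on $\C^+$ to $\R$ by means of the
Cauchy distribution, which is employed for the Anderson model in \cite{DS}.

\begin{proposition}\label{prop:avg}
For every $E\in\cT$,
\[
 \limsup_{\eta\downarrow0}\ \sup_{\xi\in\C^+}\
 \E\,\Im\frac{-1}{R_0(E+i\eta)+\xi}<\infty .
\]
\end{proposition}

\begin{proof}
Let $\nu_z^*$ be the average over $\zeta\sim\nu_z$ of the harmonic measure of
$\C^+$ seen from $\zeta$. Its density on $\R$ is
$\pi^{-1}\E[\Im\zeta/|\zeta-x|^2]$. Given $L$, let $e^{2i\varphi_z}$ be
distributed according to the harmonic measure of the unit disk seen from
$e^{2i\kappa L}$.

Harmonic measures of $\C^+$ are Cauchy distributions, and under addition of
independent variables their base points add. The harmonic measure of the disk seen
from $m$ has the moments $m^n$, $n\ge0$, so under multiplication of independent
variables the base points multiply. By \eqref{eq:rec}, $\nu_z^*$ is therefore a
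real solution for the angle $\varphi_z$.

As $\eta\downarrow0$, $\varphi_z$ converges in law, modulo $\pi$, to $kL$. Since
$k\notin\cD$, the condition on the angle in Lemma~\ref{lem:dens} holds for all
small $\eta$ with one value of $r$. Let $\varepsilon$ be the corresponding
constant. By Theorem~\ref{thm:limit} all limit laws at $E$ are carried by $\C^+$,
so there is a $t>0$ with $\nu_z(\Im\zeta<t)\le\varepsilon$ for all small $\eta$.
The points with $\Im\zeta\ge t$ contribute at most $1/(\pi t)$ to the density of
$\nu_z^*$. Lemma~\ref{lem:dens} now gives, uniformly for small $\eta$,
\begin{equation}\label{eq:poisson}
 \sup_{x\in\R}\E\,\frac{\Im\zeta_0}{|\zeta_0-x|^2}\le C .
\end{equation}

It remains to replace $\zeta_0=R_0/\kappa$ by $\zeta':=R_0/k$. On the first edge
the solution in \eqref{eq:im} is $\cos(\kappa x)+R_0\sin(\kappa x)/\kappa$, so
$\|\psi\|^2\ge c(1+|R_0|^2)\ge c|R_0|$. Hence
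\[
 |\zeta'-\zeta_0|\le C\eta|R_0|\le C\min\{\Im\zeta_0,\Im\zeta'\}.
\]
It follows that $\Im\zeta'\le C\Im\zeta_0$ and $|\zeta_0-x|\le C|\zeta'-x|$ for
real $x$. Thus \eqref{eq:poisson} holds for $\zeta'$, which is the required bound
for real $\xi$. The Poisson formula extends it to $\xi\in\C^+$.
\end{proof}

\subsection{Proof of the main result}

For an inner vertex $v$ let $\mu_v$ be the positive measure determined by
\[
 \Im G(v,v;E+i\eta)=\int\frac{\eta\,\mu_v(dt)}{(t-E)^2+\eta^2}.
\]
We recall that the AC part of a positive measure has as its density $\pi^{-1}$
times the boundary value of this integral, while the singular part is carried by
the set where the integral tends to infinity as $\eta\downarrow0$. By
Lemma~\ref{lem:vert}, $H$ is the direct sum of two parts. The spectral type of the
first is that of the family $(\mu_v)$. Almost surely the second is pure point with
eigenvalues in $\{k^2:k\in\cD\}$, and it is absent if $p_{\rm at}\le1/K$.

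\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) For almost every $E\in\cT$ the law of $\zeta_e(E+i0)$ is a limit law. By
Theorem~\ref{thm:limit} and Fubini's theorem, almost surely
\begin{equation}\label{eq:pos}
 0<\Im R_e(E+i0)<\infty\qquad\text{for all $e$ and almost all }E\in\Sigma .
\end{equation}
By \eqref{eq:green}, $\mu_v$ then has a positive density almost everywhere on
$\Sigma$. As $\Sigma$ is the closure of an open set,
$\Sigma\subset\sigma_{\rm ac}(H)$. The statement about
$\R\setminus(\Sigma\cup\Sigma_0)$ is Lemma~\ref{lem:gap}. It implies that
$\sigma(H)\setminus\Sigma$ is countable, so $\sigma_{\rm ac}(H)=\Sigma$.

(ii) It suffices to show that, for each $v$, the singular part of $\mu_v$ almost
surely vanishes on $\cT$. Let $f_1\ne f_2$ be forward edges at $v$. By
\eqref{eq:green}, $\Im G(v,v;z)\le1/\Im R_{f_1}(z)$. Within $\cT$ the singular
part of $\mu_v$ is therefore carried by
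\[
 Z:=\{E\in\cT:\Im R_{f_1}(E+i\eta)\to0\text{ as }\eta\downarrow0\},
\]
which is almost surely a Lebesgue null set by \eqref{eq:pos}.

Let $\bar\mu$ be the average of $\mu_v$ over the lengths of $f_2$ and its
descendants, the other lengths being fixed. By \eqref{eq:green} and
Proposition~\ref{prop:avg}, the Poisson integral of $\bar\mu$ stays bounded as
$\eta\downarrow0$ at every $E\in\cT$. So $\bar\mu$ has no singular part on $\cT$,
and $\bar\mu(Z)=0$. Since $Z$ does not depend on the lengths over which we
averaged, $\mu_v(Z)=0$ almost surely.

(iii) Now $\mathcal Z$ is countable, and it suffices to show that
$\mu_v(\{E\})=0$ almost surely for each fixed $E>0$. Write the sum in
\eqref{eq:green} as $R_{f_2}+\xi$, where $\xi\in\C^+$ is independent of $R_{f_2}$.
If $\mu_v(\{E\})>0$, this sum tends to $0$ as $\eta\downarrow0$. Suppose that this
has positive probability, and take a subsequential limit of the joint law of
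$(R_{f_2},\xi)$ on $(\C^+\cup\Rh)^2$. The limit is a product measure, and it
charges the closed set $\{(x,-x):x\in\Rh\}$. Its first factor must then have an
atom in $\Rh$, contrary to Lemma~\ref{lem:atoms}. The last statement follows from
(i), since $p_{\rm at}<1$ implies $\Sigma_0=\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:main}(i) and Lemma~\ref{lem:sets}, both sides equal the
measure of $I\cap\{k^2:k\in\Omega_\lambda\}$, where $\Omega_\lambda$ is defined by
$\Lambda=\ell\exp(\lambda\supp\omega_0)$. Let $\Gamma_\lambda$ be the
corresponding set of Lemma~\ref{lem:sets}. For fixed $k$, the conditions
$k\in\Omega_\lambda$ and $k\in\Gamma_\lambda$ exclude each other and are open in
$\lambda$. For fixed $\lambda$, one of them holds for almost every $k$. If $I$ is
bounded above, continuity follows by dominated convergence. Otherwise the measure
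is infinite for all $\lambda$, since $\Sigma$ contains the bands of an equilateral
tree.
\end{proof}

\section{Extensions and complements}\label{sec:ext}

\subsection{The tree without a root}

Theorem~\ref{thm:main} holds also on the $(K+1)$-regular tree with Kirchhoff
conditions at all vertices, in the form stated for $\alpha=0$. To see this, orient
the edges away from a fixed end, so that every vertex has $K$ forward edges. The
forward WT functions have the same law as before, and \eqref{eq:green} remains
valid. Section~\ref{sec:spec} and the appendix then apply with the root omitted.
In particular, for $p_{\rm at}\le1/K$ the Laplacian on this tree almost surely has
purely AC spectrum, equal to $\Sigma$.

\subsection{Optimality of the condition on the atoms}

Suppose that $\rho(\{\ell\})>1/K$. The edges of length $\ell$ then form
supercritical Galton--Watson trees. When infinite, such a tree almost surely
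carries a unit flow to infinity of finite energy \cite{Ly}. Almost surely some
inner vertex has two forward edges at which such flows begin. Let $(j_e)$ be their
difference, and set $\psi_e(x):=j_e\sin(2\pi x/\ell)$. This function is
square-integrable, vanishes at all vertices and satisfies \eqref{eq:bc}. Hence
$(2\pi/\ell)^2$ is an eigenvalue for every $\alpha$. If the rest of $\rho$ is
non-zero and atomless, this eigenvalue lies in $\Sigma$ by
Theorem~\ref{thm:main}(i). So $1/K$ cannot be replaced by a larger constant in
Theorem~\ref{thm:main}(iii).

\appendix
\section{Appendix: Spectral gaps and vertex measures}

\subsection{The gaps}

\begin{lemma}\label{lem:sets}
Let $\Gamma$ be the set of $k>0$ for which $k\Lambda\subset(0,\theta)+\pi\Z$ or
$k\Lambda\subset(-\theta,0)+\pi\Z$. Then $(0,\infty)\setminus(\Omega\cup\Gamma)$
is locally finite, and each of its points satisfies $k^2\in\Sigma\cup\Sigma_0$.
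\end{lemma}

\begin{proof}
The set in question is closed, and all small $k$ belong to $\Gamma$. Let $k$ be one
of its points, say with $k\Lambda\subset[0,\theta]+\pi\Z$; the other case is
symmetric. Since $k\notin\Gamma$, the set $k\Lambda$ meets $\theta+\pi\Z$ or
$\pi\Z$. All $k'$ slightly above $k$ lie in $\Omega$ if $k\Lambda$ meets
$\theta+\pi\Z$, and in $\Gamma$ otherwise. All $k'$ slightly below $k$ lie in
$\Omega$ if $k\Lambda$ meets $\pi\Z$ without being contained in it, and in
$\Gamma$ otherwise. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:gap}
Suppose that all $L_e$ lie in $\Lambda$. For $\alpha=0$ we have
$\sigma(H)\subset\Sigma\cup\Sigma_0$. For other $\alpha$, the spectrum in each
component of the complement consists of at most one simple eigenvalue.
\end{lemma}

\begin{proof}
Let $\alpha=0$ and $k\in\Gamma$. The angles $\vartheta_e:=\dist(kL_e,\pi\Z)$ lie
in a compact subset of $(0,\theta)$, and all $\cot(kL_e)$ have the same sign. Let
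$a$ be a square-summable function on the vertices which vanishes at the root.
Extend it along the edges as a solution of $-\psi''=k^2\psi$. The sum of the
outgoing derivatives at an inner vertex $v$ is $-k(\mathcal Ma)(v)$, where
\[
 (\mathcal Ma)(v):=\sum_{e=\{v,v'\}}\frac{a(v)\cos(kL_e)-a(v')}{\sin(kL_e)}
\]
defines a bounded self-adjoint operator.

Put $\gamma:=\arctan K^{-1/2}$. For an edge from $v$ to $v'$, use
$2|a(v)a(v')|\le t|a(v)|^2+t^{-1}|a(v')|^2$ with
$t=\cos(\gamma+\vartheta_e)/\cos\gamma>0$. Up to the common sign, the edge then
contributes to $\langle a,\mathcal Ma\rangle$ at least
\[
 \frac{(|a(v)|^2+|a(v')|^2)\cos\vartheta_e-2|a(v)a(v')|}{\sin\vartheta_e}
 \ge|a(v)|^2\tan\gamma-|a(v')|^2\tan(\gamma+\vartheta_e).
\]
Each inner vertex begins $K$ edges and ends one, and
$K\tan\gamma=\sqrt K=\tan(\gamma+\theta)$. Hence $\mathcal M\ge c$ or
$\mathcal M\le-c$, and $\mathcal M$ is invertible.

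Given a square-integrable $h$, solve $-\psi''-k^2\psi=h$ on each edge with
Dirichlet conditions. This is a uniformly bounded operation into ${\rm H}^2$. The
resulting square-summable defect in the Kirchhoff conditions is removed by adding
the extension of a suitable $a$. So $H-k^2$ is onto, and $k^2\notin\sigma(H)$.

By Lemma~\ref{lem:sets} and $H\ge0$, this gives
$\sigma(H)\subset\{0\}\cup\Sigma\cup\Sigma_0$. If $0$ were in the spectrum it would
be isolated, and hence an eigenvalue with a constant eigenfunction, which is
impossible. The last assertion holds because a change of $\alpha$ is a rank-one
perturbation of the resolvent.
\end{proof}

\subsection{States which vanish at the vertices}

\begin{lemma}\label{lem:vert}
The Hilbert space is the orthogonal sum of two reducing subspaces $\mathcal H_V$
and $\mathcal H_D$ with the following properties.
\begin{enumerate}
\item The spectral projection of a Borel set $B$ vanishes on $\mathcal H_V$ if and
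only if $\mu_v(B)=0$ for all inner vertices $v$.
\item Almost surely $\mathcal H_D$ is spanned by eigenfunctions with eigenvalues
in $\{k^2:k\in\cD\}$. If $p_{\rm at}\le1/K$, then $\mathcal H_D=\{0\}$ almost
surely.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal H_V$ be the reducing subspace generated by the vectors
$G(\cdot,v;i)$, with $v$ inner. Their spectral measures are
$(1+t^2)^{-1}\mu_v(dt)$, which gives (i).

For $h\in\mathcal H_D:=\mathcal H_V^\perp$ and non-real $z$, the function
$(H-z)^{-1}h$ vanishes at all inner vertices. It therefore equals
$(H_D-z)^{-1}h$, where $H_D$ is the direct sum of the edge operators with
Dirichlet conditions at the inner vertices. Since $H_D$ is pure point, so is $H$
on $\mathcal H_D$.

An eigenfunction in $\mathcal H_D$ vanishes at the inner vertices. If it is
non-zero on $e$, then $\psi_e'(L_e)\ne0$, so by \eqref{eq:bc} it is non-zero on
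some edge of $\mathcal N_e^+$. Thus its eigenvalue is $k^2$ for some $k>0$ such
that $kL_f\in\pi\Z$ along an infinite forward path. Almost surely no two edges
whose lengths are not atoms of $\rho$ have commensurable lengths. Hence all but at
most one of the lengths on this path are atoms, and $k\in\cD$. If
$p_{\rm at}\le1/K$, the edges whose lengths are atoms form critical or subcritical
Galton--Watson trees, and almost surely there is no such path.
\end{proof}

\end{document}
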